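\documentclass[leqno]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Rc}{\operatorname{Rc}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\gt}{\tilde{g}}
\newcommand{\oh}{\hat{\omega}}

\begin{document}

\title{Strong backwards uniqueness of the K\"ahler-Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a complete solution to the K\"ahler-Ricci flow whose curvature is bounded at one time has bounded curvature for a definite earlier time, and is uniquely determined there. Nothing is assumed about the injectivity radius, or about the curvature at any other time. The estimate cannot be localized: in every real dimension $n\geq 4$, backward pseudolocality for the Ricci flow fails on collapsed balls.
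\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a connected manifold of dimension $n$. By a \emph{complete solution} to Hamilton's Ricci flow \cite{H1}
\begin{equation}\label{eq:rf}
\frac{\partial}{\partial t} g = -2\Rc(g)
\end{equation}
on $M\times[0,T]$, we mean a smooth solution for which every $g(t)$ is complete. We call it a solution to the \emph{K\"ahler-Ricci flow} if $n=2m$ and the metrics are K\"ahler for a fixed complex structure.

Among complete solutions of uniformly bounded curvature, one time slice determines both the future, by Chen-Zhu \cite{CZ}, and the past, by Kotschwar \cite{K}. The curvature bound plays the part of Tychonoff's growth condition for the heat equation. In the forward direction it can often be dropped, a nonlinear phenomenon known as \emph{strong uniqueness}. This was discovered by Chen \cite{C} in low dimensions and proved for all surfaces by Topping \cite{T}. Recently, Huang-Peng established it for initial metrics with lower bounds on Ricci curvature and injectivity radius \cite{HP2} and, for the K\"ahler-Ricci flow, for complete initial metrics of bounded Ricci curvature \cite{HP1}.

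Here we prove a strong uniqueness theorem in the backward direction.

\begin{theorem}\label{thm:bu}
Let $g(t)$ be a complete solution to the K\"ahler-Ricci flow on $M\times[0,T]$ with $|\Rm|\leq K$ at the single time $t=T$. Let $\gt(t)$ be a complete solution to \eqref{eq:rf} on $M\times[0,T]$ with $\gt(T)=g(T)$.
\begin{enumerate}
\item If $\gt$ has uniformly bounded curvature, then $g=\gt$ on $M\times[0,T]$.
\item If $\gt$ is a solution to the K\"ahler-Ricci flow, then $g(t)=\gt(t)$ whenever $T-t\leq c/(K+T^{-1})$, where $c=c(m)>0$.
\end{enumerate}
\end{theorem}

The applications in \cite{K} to isometries and solitons extend accordingly.

\begin{theorem}\label{thm:sol}
Let $g(t)$ be as in Theorem \ref{thm:bu}. Every isometry of $g(T)$ is an isometry of $g(t)$ for $T-t\leq c/(K+T^{-1})$. If $g(T)$ is Einstein, or is a steady or shrinking Ricci soliton, then $g(t)$ is the associated self-similar solution on all of $[0,T]$.
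\end{theorem}

Both theorems rest on the following a priori estimate, which is our main result. It says that Shi's derivative estimates \cite{S1} hold with a curvature bound at the current time only, and that the doubling-time estimate holds backward in time.

\begin{theorem}\label{thm:est}
There are constants $c=c(m)\in(0,1)$ and $C_k=C_k(m)$ with the following property. Let $g(t)$ be a complete solution to the K\"ahler-Ricci flow on $M\times[0,T]$ with $|\Rm|\leq K$ at $t=T$, and put $Q=K+T^{-1}$. Then
\[
|\Rm|\leq 2Q,\qquad |\nabla^{k}\Rm|\leq C_kQ^{1+k/2}\quad(k\geq1)
\]
on $M\times[T-c/Q,\,T]$.
\end{theorem}

Along a complete solution, the curvature can become unbounded and later become bounded again, even on a surface \cite{GT}. Theorem \ref{thm:est} limits the speed of such a recovery.

\begin{corollary}\label{cor:lip}
Let $g(t)$ be any complete solution to the K\"ahler-Ricci flow on $M\times[0,T]$, and let $K(t)=\sup_M|\Rm|(\cdot,t)\in[0,\infty]$. Then $t\mapsto(K(t)+t^{-1})^{-1}$ is Lipschitz on $(0,T]$, with a constant depending only on $m$.
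\end{corollary}

The closest earlier results are the \emph{backward pseudolocality} theorems. These assume a curvature bound on a ball at the final time and give a bound on a smaller ball at slightly earlier times. Bamler-Zhang \cite{BZ} proved such a theorem for noncollapsed solutions of bounded scalar curvature. Bamler \cite[Theorem 2.47]{B} removed the scalar curvature bound on closed manifolds, keeping a lower bound on the volume of the final ball. Li-Qu-Song-Wu \cite[Theorem 1.5]{LQSW}, confirming an estimate proposed by Ge-Jiang \cite{GJ}, removed the volume bound, keeping a scalar curvature bound along the flow.

It is natural to try to prove Theorem \ref{thm:est} by removing both hypotheses at once. We show that this is impossible.

\begin{theorem}\label{thm:ex}
For every $n\geq4$ and $\epsilon\in(0,1)$, there are a solution to \eqref{eq:rf} on a closed $n$-manifold, defined for $t\in[-1,0]$, and a point $p$, such that
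\begin{equation}\label{eq:ex}
|\Rm|(\cdot,0)\leq\epsilon\ \text{ on }B_{g(0)}(p,1),\qquad\text{but}\qquad R(p,-\epsilon)\geq\epsilon^{-2}.
\end{equation}
For every $m\geq2$, there is also a complete eternal solution to the K\"ahler-Ricci flow of bounded curvature which satisfies \eqref{eq:ex}.
\end{theorem}

The examples come from the steady solitons of Taub-NUT type found by Apostolov-Cifarelli \cite{AC}. In a suitable range of parameters, such a soliton describes a small core of high curvature which crosses an almost flat region at high speed and leaves a thin wake. The bad set is necessarily thin: in every dimension, and with no K\"ahler assumption, the metric changes little at most points.

\begin{theorem}\label{thm:most}
Let $g(t)$, $t\in[-1,0]$, solve \eqref{eq:rf} on a closed $n$-manifold, with $|\Rc|(\cdot,0)\leq1$ on $B_{g(0)}(p,2)$. Put $B=B_{g(0)}(p,1)$. Then, for $0<\tau\leq1/2$ and $0<\epsilon\leq1$,
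\[
\vol_{g(0)}\Big\{x\in B:\int_{-\tau}^0|\Rc|(x,t)\,dt>\epsilon\Big\}\leq C(n)\,\frac{\tau}{\epsilon^2}\,\vol_{g(0)}(B).
\]
\end{theorem}

In view of Theorem \ref{thm:ex}, the proof of Theorem \ref{thm:est} has to be global. We work with the K\"ahler potential $\varphi$, normalized to vanish at the \emph{final} time. The lower bound on scalar curvature bounds $\varphi$ from above. By the concavity of $\log\det$, the difference between this upper bound and $\varphi$ is then, up to a small error, a nonnegative subsolution of a backward heat equation, for which terminal data are the natural data. This carries an integral bound on $\varphi$ back to an earlier time.

From that time we run the flow forward and use its smoothing effect. The barrier is modelled on those of Guedj-Zeriahi \cite{GZ} and Di Nezza-Lu \cite{DL} for compact manifolds. We assemble it from local solutions on non-injective charts, so that the injectivity radius never enters. To compare it with $\varphi$ without any control at infinity, we use Chen's localization \cite{C}. As in \cite{HP1}, the scalar curvature bound supplies the quadratic differential inequality which that argument requires.

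The proof uses the K\"ahler condition throughout. We do not know whether Theorems \ref{thm:bu} and \ref{thm:est} hold for general Riemannian solutions with a collapsed final slice.

In the next section we reduce Theorem \ref{thm:est} to an estimate for a scalar equation, which we prove in Section \ref{sec:est}. Theorems \ref{thm:bu}--\ref{thm:est} and Corollary \ref{cor:lip} are deduced in Section \ref{sec:bu}. The last section, which is independent of the others, contains the proofs of Theorems \ref{thm:ex} and \ref{thm:most}.

\section{Reduction to a scalar equation}

We write $\omega_t$ and $\rho_t$ for the K\"ahler and Ricci forms of $g(t)$, and put $dd^c=2\sqrt{-1}\,\partial\bar\partial$. Then $\tr_\omega\omega=m$, and $\tr_\omega dd^cu=\Delta u$ is the Riemannian Laplacian. We set $\Box=\partial_t-\Delta_{g(t)}$. The ball of radius $r$ about $0\in\mathbb{C}^m$ is $B_r$, and the Euclidean K\"ahler form is $\omega_E=\frac14dd^c|z|^2$. Until Section \ref{sec:local}, $C$ and $c$ denote positive constants depending only on $m$.

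After rescaling, Theorem \ref{thm:est} will follow from a bound on the metric.

\begin{proposition}\label{prop:main}
There is $\delta=\delta(m)\in(0,1/6]$ such that any complete solution to the K\"ahler-Ricci flow on $M\times[-\delta^{-1},0]$ with $|\Rm|(\cdot,0)\leq\delta$ satisfies
\[
C^{-1}\omega_0\leq\omega_t\leq C\omega_0\qquad\text{on }M\times[-3/2,0].
\]
\end{proposition}

The proof is given at the end of Section \ref{sec:est}. We begin with a maximum principle which needs no assumption at infinity. It is essentially due to Chen \cite{C}; see also \cite[Proposition 2.1]{HP1}. A \emph{lower barrier} for a continuous function $w$ at a point is a smooth function $\underline w\leq w$, defined near the point, which equals $w$ there.

\begin{lemma}\label{lem:mp}
Let $g(t)$ be a complete solution to \eqref{eq:rf} on $M\times[t_1,t_2]$, let $w$ be continuous on this set, and let $\Lambda\geq0$. Suppose that, at every point where $t>t_1$ and $w>\Lambda$, there is a lower barrier with $\Box\underline w\leq-w^2$. Then $w\leq\Lambda+(t-t_1)^{-1}$.
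\end{lemma}

\begin{proof}
Replacing $w$ by $w-\Lambda$ and translating time, we may assume $\Lambda=t_1=0$. Fix $o\in M$ and let $d(x,t)=d_{g(t)}(o,x)$. Closed balls are compact at each time, and the metric varies continuously on compact sets. Hence $d$ is continuous and proper on $M\times[0,t_2]$. By \cite[Lemma 8.3(a)]{P}, we have $\Box d\geq-C_o$ in the barrier sense where $d\geq1$, with $C_o$ depending on the solution near $o$.

Let $\chi$ be smooth and nonincreasing, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, with $|\chi''|+2(\chi')^2/\chi\leq C$. For large $A$, put $\eta=\chi((d+C_ot)/A)$. At a positive maximum of $t\eta w$, computing with barriers,
\[
0\leq\Box(t\eta w)\leq\eta w-t\eta w^2+CtwA^{-2}.
\]
Thus $t\eta w\leq1+Ct_2A^{-2}$ everywhere, and we let $A\to\infty$.
\end{proof}

For the rest of this section and the next, $g(t)$ is as in Proposition \ref{prop:main}. We assume $\delta\leq1/(6m)$, and we will decrease $\delta$ finitely many times. The constants $C$ and $c$ do not depend on $\delta$.

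Since $\Box R=2|\Rc|^2\geq R^2/m$, Lemma \ref{lem:mp} applied to $-R/m$ gives
\begin{equation}\label{eq:scal}
R\geq-2m\delta\qquad\text{on }M\times[-3,0].
\end{equation}
Define
\[
\oh_t=\omega_0-2t\rho_0,\qquad \varphi(\cdot,t)=-\int_t^0\log\frac{\omega_{t'}^m}{\omega_0^m}\,dt'.
\]
From $\partial_t\omega_t=-2\rho_t=-2\rho_0+dd^c\log(\omega_t^m/\omega_0^m)$, we obtain
\begin{equation}\label{eq:ma}
\omega_t=\oh_t+dd^c\varphi,\qquad\dot\varphi=\log\frac{\omega_t^m}{\omega_0^m},\qquad\ddot\varphi=-R.
\end{equation}
Both $\varphi$ and $\dot\varphi$ vanish at $t=0$. So \eqref{eq:scal} implies
\begin{equation}\label{eq:oneside}
\ddot\varphi\leq1,\qquad\dot\varphi\geq-1,\qquad\varphi\leq9m\delta\qquad\text{on }M\times[-3,0].
\end{equation}
For $\delta$ small we also have, on the same set,
\begin{equation}\label{eq:ref}
\tfrac12\omega_0\leq\oh_t\leq2\omega_0,\qquad\tr_{\omega_0}\oh_t\leq m+C\delta.
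\end{equation}
What is missing is a lower bound for $\varphi$. We will obtain it using charts which need not be injective.

\begin{lemma}\label{lem:charts}
There is $N=N(m)\geq1$ such that, if $\delta$ is small enough, then for every $p\in M$ there is a local biholomorphism $\pi_p:B_1\to M$ with
\[
\pi_p(0)=p,\qquad N^{-1}\omega_E\leq\pi_p^*\omega_0\leq N\omega_E.
\]
\end{lemma}

\begin{proof}
The metric $\delta\omega_0$ has curvature at most $1$. By Shi \cite{S1,S2}, it is $C$-bi-Lipschitz to a complete K\"ahler metric whose curvature tensor and all of its derivatives have bounds depending only on $m$ and the order. By \cite[Theorem 9]{WY}, the latter metric has quasi-bounded geometry. In particular, it has charts of the stated kind on a ball $B_{r_0}$, with $r_0$ and the distortion depending only on $m$. Dilating, we obtain charts for $\omega_0$ with the same distortion as for $\delta\omega_0$, on a ball of radius $r_0\delta^{-1/2}\geq1$.
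\end{proof}

\section{Estimates for the potential}\label{sec:est}

Fix $s=1/(10\sqrt N)$, and put
\[
\psi=9m\delta-\varphi.
\]
By \eqref{eq:oneside}, $\psi\geq0$ on $M\times[-3,0]$.

\subsection{Local estimates}

In this subsection we work in one chart $\pi_p$ and omit the pull-back from the notation. The first lemma is the step which goes backward in time.

\begin{lemma}\label{lem:back}
If $\delta$ is small enough, then $\inf_{B_s}\psi(\cdot,-3)<1/4$.
\end{lemma}

\begin{proof}
By \eqref{eq:ma}, \eqref{eq:ref}, and the inequality $\log x\leq x-1$,
\begin{equation}\label{eq:backheat}
-\dot\psi=\dot\varphi\leq\tr_{\omega_0}\omega_t-m\leq-\Delta_0\psi+C\delta,
\end{equation}
where $\Delta_0$ is the Laplacian of $\omega_0$. Let $q=s^2-|z|^2$ and $\eta=q^3$ on $B_s$. Then
\[
\Delta_0\eta=6q|\nabla q|^2_{\omega_0}+3q^2\Delta_0q\geq24N^{-1}q|z|^2-12mNq^2.
\]
The right side is nonnegative where $q\leq s^2/(2mN^2)$, and is at least $-Cq^3$ elsewhere. Thus $\Delta_0\eta\geq-C\eta$.

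Let $I(t)$ be the average of $\psi(\cdot,t)$ with respect to $\eta\,\omega_0^m$ on $B_s$. We multiply \eqref{eq:backheat} by $\eta$ and integrate by parts. There are no boundary terms, and $\psi\geq0$, so $-I'\leq CI+C\delta$. Since $I(0)=9m\delta$, we conclude that $I(-3)\leq C\delta$.
\end{proof}

Write $\phi=\varphi(\cdot,-3)$. Plurisubharmonicity improves the last lemma to exponential integrability.

\begin{lemma}\label{lem:exp}
We have $\int_{B_s}e^{-2\phi}\,\omega_E^m\leq C$.
\end{lemma}

\begin{proof}
We use H\"ormander's estimate \cite[\S4.4]{Ho}: if $v$ is plurisubharmonic on $B_1$, $v<1$, and $v(0)=0$, then $\int_{B_{1/2}}e^{-v}\omega_E^m\leq C$.

Since $dd^c\phi\geq-\oh_{-3}\geq-2N\omega_E$, the function
\[
v=-2\psi(\cdot,-3)+N(|z|^2-25s^2)
\]
is plurisubharmonic and nonpositive on $B_{5s}$. As $25Ns^2=1/4$, Lemma \ref{lem:back} provides $z_0\in B_s$ with $v(z_0)\geq-3/4$. We apply the estimate to $v-v(z_0)$ on the ball of radius $4s$ about $z_0$. The concentric ball of radius $2s$ contains $B_s$, and $-2\phi\leq2\psi\leq-v$ there.
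\end{proof}

\begin{lemma}\label{lem:localbar}
There are $c_0=c_0(m)>0$ and $V\in C^\infty(\overline{B}_s)$ such that $V\leq1$, $V=0$ on $\partial B_s$, $V>0$ on $B_{s/2}$, and
\begin{equation}\label{eq:sub}
\oh_{-2}+dd^cV>0,\qquad(\oh_{-2}+dd^cV)^m\geq c_0e^{-\phi}\omega_0^m.
\end{equation}
\end{lemma}

\begin{proof}
By \cite{CKNS}, the Dirichlet problem
\[
(dd^cU)^m=e^{-\phi}\omega_E^m\ \text{ in }B_s,\qquad U=0\ \text{ on }\partial B_s,
\]
has a strictly plurisubharmonic solution $U\in C^\infty(\overline B_s)$. Its supremum norm is bounded in terms of $m$, $s$, and the $L^2$ norm of the density \cite{CP}. So Lemma \ref{lem:exp} gives $-A\leq U\leq0$ with $A=A(m)$. Put
\[
\gamma=\frac1{8N},\qquad\beta=\frac{\gamma s^2}{2A},\qquad V=\beta U+\gamma(s^2-|z|^2).
\]
Then $V\leq\gamma s^2\leq1$, and $V\geq\gamma s^2/4$ on $B_{s/2}$. Moreover, $\oh_{-2}\geq\frac12\omega_0\geq4\gamma\omega_E$, so $\oh_{-2}+dd^cV\geq\beta\,dd^cU$. This gives \eqref{eq:sub} with $c_0=(\beta/N)^m$.
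\end{proof}

\subsection{Global estimates}

We combine the local functions by taking their maximum over all sheets of all charts. Unlike a sum, the maximum does not see the number of sheets.

\begin{lemma}\label{lem:globalbar}
There is a continuous function $u:M\to(0,1]$ which has, at every point, a lower barrier $\underline u$ satisfying \eqref{eq:sub} in place of $V$.
\end{lemma}

\begin{proof}
The set $\pi_p(B_{s/2})$ is a neighborhood of $p$, and $\pi_p(\overline B_s)\subset B_{g(0)}(p,1)$. By completeness, we can choose charts $\pi_j$ such that the sets $\pi_j(B_{s/2})$ cover $M$ and the family $\pi_j(\overline B_s)$ is locally finite. With $V_j$ given by Lemma \ref{lem:localbar}, define
\[
u(x)=\max\{V_j(z): z\in\overline B_s,\ \pi_j(z)=x\}.
\]
The maximum is over finitely many pairs $(j,z)$, and $0<u\leq1$. By compactness of $\overline B_s$ and local finiteness, $u$ is upper semicontinuous.

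Since $u(x)>0$, the maximum is attained at a pair with $z\in B_s$. Composing $V_j$ with the local inverse of $\pi_j$ which takes $x$ to $z$, we obtain the required barrier. Its existence also shows that $u$ is lower semicontinuous.
\end{proof}

We now come to the main step.

\begin{lemma}\label{lem:c0}
We have $|\varphi|\leq C$ on $M\times[-2,0]$, and $\dot\varphi\leq C$ on $M\times[-3/2,0]$.
\end{lemma}

\begin{proof}
For $t\in[-3,-2]$, put $\sigma=t+3$ and
\[
w=(1-\sigma)\phi+\sigma u-\varphi,\qquad Y=\dot w+1=u-\phi-\dot\varphi+1.
\]
At each point of $M$, the function $w$ is smooth in time, vanishes at $\sigma=0$, and satisfies $\ddot w=-\ddot\varphi\geq-1$. Therefore
\begin{equation}\label{eq:wY}
w\leq\sigma Y.
\end{equation}

Fix a point with $\sigma>0$, and let $\underline w$ be the lower barrier obtained by replacing $u$ with $\underline u$. Since $\oh_t=(1-\sigma)\oh_{-3}+\sigma\oh_{-2}$, equation \eqref{eq:ma} gives
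\[
\omega_t+dd^c\underline w=(1-\sigma)\omega_{-3}+\sigma(\oh_{-2}+dd^c\underline u).
\]
We discard the first term on the right and take the trace with respect to $\omega_t$. By \eqref{eq:sub} and the arithmetic-geometric mean inequality,
\[
m+\Delta\underline w\geq m\sigma\big(c_0e^{-\phi-\dot\varphi}\big)^{1/m}\geq c\,\sigma e^{Y/m}.
\]
If $w>\Lambda\geq1$ at our point, then \eqref{eq:wY} shows that $Y\geq w>\Lambda$ and $\sigma\geq1/Y$. So, for $\Lambda=\Lambda(m)$ large,
\[
\Box\underline w\leq Y+m-cY^{-1}e^{Y/m}\leq-Y^2\leq-w^2.
\]
Lemma \ref{lem:mp} now gives $w(\cdot,-2)\leq\Lambda+1$. As $u>0$, this implies $\varphi(\cdot,-2)\geq-\Lambda-1$.

Together with \eqref{eq:oneside}, this bounds $|\varphi|$ on $M\times[-2,0]$. Finally, $\ddot\varphi\leq1$ implies
\[
\dot\varphi(\cdot,t)\leq\frac{\varphi(\cdot,t)-\varphi(\cdot,-2)}{t+2}+1\leq C\qquad\text{for }-3/2\leq t\leq0.\qedhere
\]
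\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Let $S=\tr_{\omega_t}\omega_0$. The parabolic Schwarz lemma \cite{ST} is the pointwise inequality
\[
\Box\log S\leq C\,|\Rm|(\cdot,0)\,S.
\]
For $\delta$ small, the right side is at most $S/4$. On the other hand, by \eqref{eq:ma}--\eqref{eq:ref},
\[
\Box\varphi=\dot\varphi-m+\tr_{\omega_t}\oh_t\geq\tfrac12S-m-1.
\]
By Lemma \ref{lem:c0}, the function $H=\log S-\varphi$ therefore satisfies
\[
\Box H\leq m+1-\tfrac14S\leq m+1-ce^H
\]
on $M\times[-2,0]$. The last expression is at most $-H^2$ where $H>C$. Lemma \ref{lem:mp} then gives $H\leq C$, and hence $S\leq C$, on $M\times[-3/2,0]$.

This bounds the eigenvalues of $\omega_t$ with respect to $\omega_0$ from below. Their product $e^{\dot\varphi}$ is bounded above by Lemma \ref{lem:c0}, so they are also bounded above.
\end{proof}

\section{Backwards uniqueness for the K\"ahler-Ricci flow}\label{sec:bu}

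\begin{proof}[Proof of Theorem \ref{thm:est}]
The solution $(Q/\delta)\,g(T+\delta t/Q)$ is defined for $t\in[-\delta^{-1},0]$, since $TQ\geq1$, and its curvature at $t=0$ is at most $\delta$. By Proposition \ref{prop:main}, its pull-back by any chart $\pi_p$ solves the K\"ahler-Ricci flow on $B_1\times[-3/2,0]$ and lies between $C^{-1}\omega_E$ and $C\omega_E$. For such a solution, the interior estimates of Sherman-Weinkove \cite{SW} give $|\nabla^k\Rm|\leq C(k,m)$ on $B_{1/2}\times[-1,0]$ for all $k\geq0$.

Since $p$ is arbitrary, the original solution satisfies $|\nabla^k\Rm|\leq C_kQ^{1+k/2}$ on $M\times[T-\delta/Q,T]$ for all $k\geq0$. By the evolution equation of $\Rm$, the function $|\Rm|$ is then $CQ^2$-Lipschitz in time on this set. So $|\Rm|\leq K+CQ^2(T-t)\leq2Q$ for $T-t\leq c/Q$.
\end{proof}

\begin{remark}
It is enough to assume that the holomorphic sectional curvature $\mathcal H$ of $g(T)$ is at most $K\geq0$, at the cost of replacing $Q$ by $CQ$. Indeed, $R(\cdot,T)\geq-m/T$ by Lemma \ref{lem:mp}. So on each unit tangent sphere, $K-\mathcal H$ is a nonnegative polynomial of degree at most four with mean at most $CQ$. It is therefore bounded by $CQ$, and $\mathcal H$ determines $\Rm$.
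\end{remark}

The remaining input is the theorem of Kotschwar \cite{K}: two complete solutions to \eqref{eq:rf} of uniformly bounded curvature on $M\times[t_1,t_2]$ which agree at $t_2$ agree throughout.

\begin{proof}[Proof of Theorem \ref{thm:bu}]
In case (2), Theorem \ref{thm:est} bounds the curvature of both solutions on the stated interval, and \cite{K} applies.

In case (1), let $t_0$ be the least time such that $g=\gt$ on $M\times[t_0,T]$, and suppose $t_0>0$. The metric $g(t_0)=\gt(t_0)$ has bounded curvature. By Theorem \ref{thm:est}, applied on $[0,t_0]$, the solution $g$ has uniformly bounded curvature on $[t_1,t_0]$ for some $t_1<t_0$. By \cite{K}, $g=\gt$ on this interval, contrary to the choice of $t_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sol}]
If $\Phi$ is an isometry of $g(T)$, then $\Phi^*g(t)$ is a complete solution to the K\"ahler-Ricci flow for the pulled-back complex structure. The first claim follows from Theorem \ref{thm:bu}(2).

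If $g(T)$ is a steady or shrinking soliton, then its soliton vector field is complete, since its Ricci curvature is bounded \cite[\S4]{K}. The associated self-similar solution exists for all $t\leq T$ with curvature at most $K$, so Theorem \ref{thm:bu}(1) applies.

If $\Rc(g(T))=-\kappa g(T)$ with $\kappa>0$, the same theorem gives $g(t)=(1-2\kappa(T-t))g(T)$ for all $t\in[0,T]$ at which the factor is positive. The factor cannot vanish on $[0,T]$, because $g(t)$ is a continuous family of metrics.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lip}]
Let $\lambda(t)=(K(t)+t^{-1})^{-1}$, and suppose $\lambda_0=\lambda(t_0)>0$. Shi's solution \cite{S1,S2} starting from $g(t_0)$ is K\"ahler, exists for time $c\lambda_0$, and has curvature at most $2/\lambda_0$. By \cite[Corollary 1.2]{HP1}, two complete solutions to the K\"ahler-Ricci flow starting from the same metric with $|\Rc|\leq C/\lambda_0$ agree for time $c\lambda_0$.

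Combining this with Theorem \ref{thm:est}, we have $K(t)\leq2/\lambda_0$ for $|t-t_0|\leq c\lambda_0$. By Shi's derivative estimates, $K$ is then $C\lambda_0^{-2}$-Lipschitz near $t_0$. It follows that $\lambda$ is $C$-Lipschitz on every interval on which it is positive, and that $\lambda(t_0)\leq C|t_0-t_1|$ whenever $\lambda(t_1)=0$. These two facts give the claim.
\end{proof}

\section{The local problem}\label{sec:local}

\subsection{Failure of backward pseudolocality}

The metrics below are the four-dimensional solitons of Taub-NUT type from \cite{AC}, written in the orthotoric form of \cite{ACG}. We include the computations, since we need their dependence on the parameters.

Fix $a,\ell>0$, and let $b=1+a\ell$. In polar coordinates $(r_i,\theta_i)$ on the factors of $\mathbb{R}^4=\mathbb{R}^2\times\mathbb{R}^2$, define
\begin{gather*}
x=\ell+\tfrac12br_1^2,\qquad y=\tfrac12r_2^2,\qquad h=x+y,\qquad\xi=\frac{\ell\theta_1}{b},\qquad\zeta=\frac{\theta_1}{b}+\theta_2,\\
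F=2x-2\ell e^{-a(x-\ell)},\qquad G=2y,\qquad\alpha=d\xi+y\,d\zeta,\qquad\beta=x\,d\zeta-d\xi.
\end{gather*}
Where $r_1r_2\neq0$, let
\begin{equation}\label{eq:soliton}
g=h\Big(\frac{dx^2}{F}+\frac{dy^2}{G}\Big)+\frac{F\alpha^2+G\beta^2}{h}.
\end{equation}

\begin{lemma}\label{lem:soliton}
The metric $g$ extends to a complete K\"ahler metric on $\mathbb{R}^4$. It satisfies $\Rc=\nabla^2f$ with $f=a(x-y)$, and
\begin{gather}
R=\frac{2a^2\ell e^{-a(x-\ell)}}{h},\qquad|\nabla h|^2=2-\frac R{a^2},\qquad\Delta h=\frac4h+\frac Ra,\label{eq:R}\\
|\Rm|\leq\frac{C\ell}{h}\Big(a+\frac1h\Big)^2,\label{eq:Rm}
\end{gather}
where $C$ is a universal constant.
\end{lemma}

\begin{proof}
We have
\[
\alpha=\frac{\ell+y}{b}\,d\theta_1+\tfrac12r_2^2\,d\theta_2,\qquad\beta=\tfrac12r_1^2\,d\theta_1+x\,d\theta_2,
\]
and $F/(b^2r_1^2)$ is a smooth positive function of $r_1^2$ which equals $1$ at $0$. Hence $g-hg_{\mathbb{R}^4}$ is a quadratic expression, with smooth coefficients, in the smooth forms $r_i\,dr_i$ and $r_i^2\,d\theta_i$. So $g$ extends smoothly. Along $\{r_i=0\}$ it is the orthogonal sum of $h(dr_i^2+r_i^2d\theta_i^2)$ and a positive definite form on the other factor. It is complete, since $h$ is proper and $|\nabla h|^2=(F+G)/h\leq2$.

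The compatible form
\[
\omega=dx\wedge\alpha+dy\wedge\beta=d(x-y)\wedge d\xi+d(xy)\wedge d\zeta
\]
is smooth and closed. The corresponding almost complex structure satisfies $d^cx=F\alpha/h$ and $d^cy=G\beta/h$. Since $\alpha+\beta=h\,d\zeta$ and $x\alpha-y\beta=h\,d\xi$, the functions
\[
z_1=\int\frac{dx}F+\int\frac{dy}G+\sqrt{-1}\,\zeta,\qquad z_2=\int\frac{x\,dx}F-\int\frac{y\,dy}G+\sqrt{-1}\,\xi
\]
are local holomorphic coordinates. Thus $g$ is K\"ahler.

In these coordinates the determinant of the metric is a constant multiple of $FG$, so $2\rho=-dd^c\log(FG)$. The identities $F'+aF=2+2ax$ and $G'-aG=2-2ay$ show that $\log(FG)+f$ differs from $2\operatorname{Re}(z_1+az_2)$ by a constant. Hence $2\rho=dd^cf$. As $f$ is a Hamiltonian of a Killing field, its Hessian is Hermitian, and $\Rc=\nabla^2f$. For functions of $x$ and $y$ we have $h\Delta v=(Fv_x)_x+(Gv_y)_y$. With $R=\Delta f$, this gives \eqref{eq:R}.

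For \eqref{eq:Rm}, note that $d^cf=2a\,d\xi-R\alpha/a$ and $d\alpha=dy\wedge(\alpha+\beta)/h$. Therefore
\[
\rho=\frac R2\Big(1+\frac1{ah}\Big)dx\wedge\alpha-\frac R{2ah}\,dy\wedge\beta.
\]
On a K\"ahler surface, $|W^+|$ is a fixed multiple of $|R|$. The metric $h^{-2}g$ is K\"ahler for the opposite orientation. Indeed, the form
\[
h^{-2}(dx\wedge\alpha-dy\wedge\beta)=-d(1/h)\wedge d\xi+d(x/h)\wedge d\zeta
\]
is closed, and changing the sign of the $y$-integrals in $z_1,z_2$ gives holomorphic coordinates. By conformal invariance, $|W^-|_g$ is thus a fixed multiple of
\[
h^{-2}R(h^{-2}g)=R+\frac{6\Delta h}h-\frac{12|\nabla h|^2}{h^2}=R\Big(1+\frac6{ah}+\frac{12}{a^2h^2}\Big).
\]
Altogether $|\Rm|\leq CR(1+1/(ah))^2$, which implies \eqref{eq:Rm}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ex}]
Taking products with flat tori, it suffices to treat real dimension four. The field $\nabla f$ is bounded and real holomorphic. Let $\Phi_t$ be the flow of $-\nabla f$. Then $g(t)=\Phi_t^*g$ is a complete eternal solution to the K\"ahler-Ricci flow. Its curvature is bounded, by \eqref{eq:Rm} and $h\geq\ell$.

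Take $a=3/\epsilon$, and let $p$ be a point with $r_1=0$ and $y=3$. Since $|\nabla h|\leq\sqrt2$, we have $h>1$ on the closed unit ball about $p$. By \eqref{eq:Rm}, we may choose $\ell\in(0,1)$ so small that $|\Rm|\leq\epsilon/2$ there.

The flow $\Phi_t$ preserves the plane $\{r_1=0\}$. On this plane,
\[
\frac{dy}{dt}=\frac{2ay}{\ell+y},\qquad R=\frac{2a^2\ell}{\ell+y}.
\]
In particular, $dy/dt\geq a$ while $y\geq\ell$. Hence $y\leq\ell$ at $\Phi_{-\epsilon}(p)$, and $R(p,-\epsilon)\geq a^2=9\epsilon^{-2}$. This proves the K\"ahler statement.

To obtain closed examples, we keep $a$ and $\ell$ fixed and double a large ball. As $h\to\infty$, the curvature tends to zero by \eqref{eq:Rm}. So do its derivatives, by Shi's local estimates and the boundedness of $\nabla f$.

Consider points $q_j\to\infty$, and lift $h-h(q_j)$ by the exponential map at $q_j$. By \eqref{eq:R} and elliptic estimates, the lifts subconverge smoothly to a harmonic function on flat $\mathbb{R}^4$ whose gradient has constant length. Such a function is affine. Hence $|\nabla^kh|\to0$ at infinity for all $k\geq2$.

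Using the gradient lines of $h$, write $g=|\nabla h|^{-2}dh^2+\gamma_h$ on $\{j-1\leq h\leq j\}$. By the preceding paragraph, this differs from the product metric $\frac12dh^2+\gamma_j$ by a tensor which tends to zero in every $C^k$ norm as $j\to\infty$. We interpolate between the two and double across $\{h=j\}$. The result is a metric on $S^4$ which contains two copies of $\{h\leq j-1\}$, and whose curvature and curvature derivatives on the remainder tend to zero. Let $g_j(t)$ be the solution to \eqref{eq:rf} which starts from this metric at $t=-1$.

Let $K_0=\sup|\Rm(g)|$. We claim that, for large $j$, the solution $g_j$ has curvature less than $2K_0$ up to $t=0$, and so exists on $[-1,0]$. If not, let $t_j\leq0$ be the first time at which the value $2K_0$ is attained, say at $q_j$. After passing to a subsequence, there are two cases.

Suppose $q_j$ stays at bounded initial distance from one of the two origins. By Hamilton's compactness theorem \cite{H2} and the uniqueness theorem \cite{CZ}, the solutions based at that origin converge to the soliton solution. Its curvature is at most $K_0$, a contradiction.

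Otherwise, the initial curvature tends to zero on balls about $q_j$ whose radii tend to infinity. Up to time $t_j$, the curvature is bounded by $2K_0$ and satisfies $\Box|\Rm|^2\leq CK_0|\Rm|^2$. The maximum principle, with a cutoff on these balls, gives $|\Rm|(q_j,t_j)\to0$. This is again a contradiction.

This proves the claim. By \cite{H2} and \cite{CZ} once more, the solutions $g_j$, based at an origin, converge smoothly on $[-1,0]$ to a solution isometric to $g(t)$. Since $g(t)$ satisfies \eqref{eq:ex} with room to spare, $g_j$ satisfies \eqref{eq:ex} for large $j$.
\end{proof}

\begin{remark}
The derivative estimates of Theorem \ref{thm:est} have no local version either, even at the final time. In the example, $\partial_tR=-2ayR/h^2$ at $(p,0)$. If we fix a small value of $a^2\ell$ and let $a\to\infty$, then the curvature on the unit ball about $p$ stays small, while $|\partial_tR|(p,0)\to\infty$. Hence $|\nabla^2\Rm|(p,0)\to\infty$.
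\end{remark}

\subsection{An estimate at most points}

The last proof uses Perelman's $\mathcal F$-functional \cite{P} and integral bounds of the kind in \cite{B}. The additional observation is that these bounds prevent a conjugate heat flow, regarded as a family of measures on the fixed manifold $M$, from moving quickly.

\begin{proof}[Proof of Theorem \ref{thm:most}]
Here $C$ depends only on $n$. Choose a smooth function $0\leq\eta\leq1$, supported in $B_{g(0)}(p,2)$, with $\eta=1$ on $B$ and $|\nabla\eta|\leq2$. Let $d\nu_t=e^{-f}d\mu_{g(t)}$ be the conjugate heat flow of probability measures whose density at $t=0$ is proportional to $\eta^2+\kappa$. If $\kappa>0$ is small, then by volume comparison
\[
\int_M(|\nabla f|^2+|R|)\,d\nu_0\leq C,\qquad e^{-f(\cdot,0)}\geq\frac1{C\vol_{g(0)}(B)}\ \text{ on }B.
\]

We have $R\geq-n$ for $t\geq-1/2$, and
\[
\frac d{dt}\int R\,d\nu_t=2\int|\Rc|^2d\nu_t,\qquad\frac d{dt}\int(R+|\nabla f|^2)\,d\nu_t=2\int|\Rc+\nabla^2f|^2d\nu_t.
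\]
Also, integrating by parts,
\[
\int|\nabla f|^4d\nu_t=\int\operatorname{div}(|\nabla f|^2\nabla f)\,d\nu_t\leq C\int|\nabla f|^2|\nabla^2f|\,d\nu_t.
\]
Together these give
\begin{equation}\label{eq:int}
\int_{-1/2}^0\int_M\big(|\Rc|^2+|\nabla^2f|^2+|\nabla f|^4\big)\,d\nu_t\,dt\leq C.
\end{equation}

Write $d\nu_t=q^2\,d\nu_0$ with $q>0$, so that $q(\cdot,0)=1$. The conjugate heat equation says that $2\,\partial_tq=(\Delta f-|\nabla f|^2)q$. By \eqref{eq:int}, the function
\[
E(x)=\int_{-1/2}^0\big((\partial_tq)^2+q^2|\Rc|^2\big)(x,t)\,dt
\]
therefore satisfies $\int_ME\,d\nu_0\leq C$.

Suppose $E(x)\leq\epsilon^2/(4\tau)$. By the Cauchy-Schwarz inequality, $q(x,t)\geq1/2$ for $t\in[-\tau,0]$, and then
\[
\int_{-\tau}^0|\Rc|(x,t)\,dt\leq2\sqrt{\tau E(x)}\leq\epsilon.
\]
The remaining points have $\nu_0$-measure at most $C\tau\epsilon^{-2}$. The lower bound for the density of $\nu_0$ on $B$ completes the proof.
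\end{proof}

\end{document}
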